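\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\erfc}{erfc}

\title{Borel summation of the semiclassical expansion\\ of Liouville conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the partition function and the correlation functions with heavy insertions of probabilistic Liouville conformal field theory, on a closed surface of any genus. We prove that at small coupling $\gamma$ they are determined exactly by their semiclassical expansion. The expansion exists to all orders, and its Borel transform has no singularity on the positive axis. When it is rewritten in the coupling $\gamma/(1-K\gamma)$, with $K$ a large constant, it is Borel summable and its sum is the correlation function. Previously, the leading asymptotics were known, and resummation had been studied for the three-point function on the sphere through the DOZZ formula.

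The proof does not use integrability. Its main step is an analytic continuation in $\gamma$, which rests on a dimension-free variational inequality for Gaussian integrals with complex variance.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setup of problem}

Let $\Sigma$ be a closed connected oriented Riemannian surface, with distance $d$, volume measure $v$, scalar curvature $R$ and Euler characteristic $e(\Sigma)$. We fix $\ell\ge0$ distinct points $z_1,\dots,z_\ell$ and weights such that
\begin{equation}\label{weights}
\chi_1,\dots,\chi_\ell\in(0,2),\qquad \kappa:=\sum_k\chi_k-2e(\Sigma)>0 .
\end{equation}
Given $\gamma\in(0,2)$, $\mu>0$ and $Q=\frac2\gamma+\frac\gamma2$, the \emph{Liouville correlation function} is formally
\begin{equation}\label{formal}
\int\prod_k e^{\chi_k\phi(z_k)/\gamma}\,\exp\Big(-\frac1{4\pi}\int_\Sigma\big(|\nabla\phi|^2+QR\phi+4\pi\mu e^{\gamma\phi}\big)\dd v\Big)\,D\phi .
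\end{equation}
In genus at least two we may take $\ell=0$, which gives the \emph{partition function}. The limit $\gamma\to0$, in which the central charge $1+6Q^2$ tends to infinity, is the \emph{semiclassical limit}.

The integral \eqref{formal} was introduced by Polyakov \cite{Pol}, and it has been given a meaning in two different ways. The first is perturbative. One expands around the hyperbolic metric with conical singularities at the $z_k$ and obtains a formal power series in $\gamma^2$; see Takhtajan and Teo \cite{TT} for $\ell=0$, and Menotti and Vajente \cite{MV} for the sphere. The second is probabilistic and produces a function of $\gamma$. It is due to David, Kupiainen, Rhodes and Vargas \cite{DKRV} on the sphere, and was extended to higher genus in \cite{DRV,GRV}. Our goal is to decide whether this function can be recovered from its expansion in $\gamma^2$.

For the $\phi^4$ model in two and three dimensions, the corresponding question was answered by Borel summation in the works of Eckmann, Magnen and S\'en\'eor \cite{EMS,MS}. For Liouville theory, Lacoin, Rhodes and Vargas \cite{LRV} found the leading asymptotics on the sphere, and Cercl\'e \cite{Cer} studied the semiclassical limit in the presence of a boundary. The three-point function on the sphere is given by the DOZZ formula \cite{KRV}. Harlow, Maltz and Witten \cite{HMW} related this formula to complex saddle points. Benjamin, Collier, Maloney and Meruliya \cite{BCMM} computed its expansion, showed that it diverges factorially, and found that its Borel singularities lie away from the real axis. No comparable closed formula is available in general, and we are not aware of an earlier summability result for \eqref{formal} in higher genus or with more insertions.

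\subsubsection*{Notation and conventions}
We write $t=\gamma^{-2}$ and $a_\pm=\max(\pm a,0)$. Positive constants $c,C$ may change between occurrences and may depend on $\Sigma$, $(z_k)$ and $(\chi_k)$. The same holds for the constants implicit in $\lesssim$ and $\asymp$. Other dependences are indicated. The norm of $L^2(v)$ is $\|\cdot\|_2$, and $\|x\|^2:=\frac1{2\pi}\|\nabla x\|_2^2$. We denote by $(e_\lambda)$ a real orthonormal eigenbasis of $-\Delta$, and by $P_j$, $j\ge0$, the projection onto the eigenvalues $\lambda\le4^j$. We use the standard local Weyl bound
\begin{equation}\label{weyl}
\sum_{\lambda\le4^j}\big(e_\lambda(z)^2+4^{-j}|\nabla e_\lambda(z)|^2\big)\lesssim4^j .
\end{equation}

\subsection{The quantum theory and its classical action}

Let $G$ be the kernel of $2\pi(-\Delta)^{-1}$ on functions of mean zero, and let $X$ be the centred Gaussian field with covariance $G$. For a Gaussian field $Y$, we write $\wick{e^{\gamma Y}}$ for the multiplicative chaos normalised to have mean one. By \cite{DKRV,DRV,GRV}, the rigorous version of \eqref{formal} is
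\begin{equation}\label{corr}
\gamma^{-1}e^{c_1\gamma^{-2}+c_2+c_3\gamma^2}\mu^{-s}\,\Gamma(s)\,\E[M^{-s}],\qquad
M:=\int_\Sigma f\,e^{\gamma^2h}\,\wick{e^{\gamma X}}\dd v,\qquad s:=\kappa t+s_0 .
\end{equation}
Here $s_0=-e(\Sigma)/2$, the $c_i$ are explicit real numbers, and $h$ and $\log f-\sum_k\chi_kG(\cdot,z_k)$ are smooth functions independent of $\gamma$. In particular,
\begin{equation}\label{fbound}
f\asymp\max\big\{1,\ \max_k d(\cdot,z_k)^{-\chi_k}\big\},
\end{equation}
so $f\in L^q(v)$ for some $q>1$.

The classical action is $\frac12\|x\|^2+\kappa\log\int fe^x\dd v$, defined on the functions $x\in H^1(\Sigma)$ of mean zero. It is finite by the Moser--Trudinger inequality, coercive and strictly convex. Let $x_*$ be its minimiser and $S_*$ its minimum. The probability measure $\nu$ proportional to $fe^{x_*}v$ is the normalised area of the hyperbolic metric. The Euler--Lagrange equation reads $x_*=-\kappa G\nu$, so $x_*$ is bounded and $\mathrm d\nu/\mathrm dv\asymp f$. Since the other factors in \eqref{corr} are explicit, we study
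\begin{equation}\label{Zdef}
Z(t):=e^{tS_*}\,\E[M^{-s}] .
\end{equation}

\subsection{Statement of the main results}

We assume \eqref{weights} throughout. The first result describes the Borel transform.

\begin{theorem}[The Borel transform]\label{thmA}
There is a real analytic function $B$ on $[0,\infty)$ such that, for every $A>0$,
\begin{equation}\label{eqA}
Z(t)=t\int_0^Ae^{-tu}B(u)\dd u+O_A(e^{-At})\qquad\text{as }t\to+\infty .
\end{equation}
In particular, $Z$ has an asymptotic expansion $\sum_na_n\gamma^{2n}$, and its Borel transform $\sum_na_nu^n/n!=B(u)$ converges near $0$ and continues analytically along the whole positive axis.
\end{theorem}

This does not yet determine $Z$, since \eqref{eqA} does not detect a term such as $e^{-t^2}$. To exclude such terms we pass to complex coupling. For $K>0$ let
\[
\Omega_K:=\{t\in\C:\ \re t>K|t|^{1/2}\}.
\]

\begin{theorem}[Complex coupling]\label{thmB}
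There are $K_0,C_0>0$ such that $Z$ extends holomorphically to $\Omega_{K_0}$ and satisfies $|Z(t)|\le e^{C_0\re t}$ there.
\end{theorem}

We can now state the summation theorem. Put $g=\gamma/(1-K\gamma)$, and define $b_n$ by the identity of formal series
\begin{equation}\label{bn}
\sum_{n\ge0}b_ng^n=\sum_{n\ge0}a_n\Big(\frac g{1+Kg}\Big)^{2n}.
\end{equation}

\begin{theorem}[Borel summation]\label{thmC}
Let $K$ be sufficiently large. Then $B_K(u):=\sum_nb_nu^{n/2}/\Gamma(1+n/2)$ converges for small $u$, continues analytically along $(0,\infty)$, and is $O_\epsilon(e^{\epsilon u})$ there for every $\epsilon>0$. For all $0<\gamma<1/K$ we have
\begin{equation}\label{eqC}
Z(\gamma^{-2})=\frac1{g^2}\int_0^\infty e^{-u/g^2}B_K(u)\dd u .
\end{equation}
\end{theorem}

We add some comments on these statements. Each $b_n$ is a finite linear combination of the $a_k$. Hence the sequence $(a_n)$ determines the correlation function for all small $\gamma$, and no non-perturbative correction has to be added. In particular, two functions of the form \eqref{Zdef} which agree to all orders are equal for small $\gamma$.

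We do not prove that $B$ itself grows at most exponentially, so we do not know whether one may take $K=0$. The change of coupling serves only to make the Laplace integral converge at infinity. Indeed, \eqref{eqC} is the ordinary Borel integral of $B$, evaluated by a regular summation method; see Remark \ref{regular}. Replacing $t$ by an asymptotically equivalent variable in this way is an instance of \'Ecalle's pseudo-deceleration \cite{Eca}.

The $a_n$ are the coefficients of the expansion of the probabilistic theory. We do not compare them graph by graph with the regularisation scheme of \cite{TT}. We also make no claim of uniformity as the surface degenerates.

\subsection{Strategy of proof}

For Theorem \ref{thmA}, we keep finitely many modes of the field and expand in the remaining ones. The $k$-th term of this expansion is of size $\eta^k$, where $\eta$ tends to zero as more modes are kept. Convexity of the action allows us to continue the Borel transform of each term to a neighbourhood of $[0,A]$ which does not depend on the number of modes. For small $\eta$ the terms can therefore be summed.

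The usual route to summability is the Nevanlinna--Sokal theorem \cite{Sok}. For $\phi^4$, the required analyticity in finite volume comes from the linear dependence of the action on the coupling. Here the coupling is the variance of the field. The chaos $M$ is analytic in $\gamma$ \cite{LRVc}, but nothing prevents it from vanishing for complex $\gamma$, so this does not continue $\E[M^{-s}]$. One can instead keep the field real and make the Gaussian weight complex. Taking absolute values then costs a factor $(|t|/\re t)^{1/2}$ for each of infinitely many modes.

We replace this estimate by Lemma \ref{BD}. It is a complex analogue of the Bou\'e--Dupuis formula \cite{BD}, in the infimum-convolution form of \cite{Mau,BoG}. As in the method of Barashkov and Gubinelli \cite{BaG}, we apply it one scale at a time. The field becomes the sum of a small complex noise, an unknown real shift with a quadratic penalty, and an imaginary shift which we may choose at a quadratic cost. We choose the latter so that the field is real wherever the local mass is not small. The cost of doing so can be absorbed when $\re t\ge K|t|^{1/2}$.

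\subsection{Structure of the paper}

Section \ref{sec2} treats real coupling and proves Theorem \ref{thmA}. Section \ref{sec3} treats complex coupling and proves Theorem \ref{thmB}. In Section \ref{sec4} we combine the two to obtain Theorem \ref{thmC}. Appendix \ref{app} contains the proof of an auxiliary lemma on the regularisation.

\section{Analysis at real coupling}\label{sec2}

\subsection{General framework}

Let $X^\nu:=X-\int X\dd\nu$. We factor $e^{\gamma\int X\mathrm d\nu}$ out of $M$ and remove it from $\E[M^{-s}]$ by the Cameron--Martin formula. This shifts $\gamma X$ by $-s\gamma^2G\nu=x_*-s_0\gamma^2G\nu$, and gives
\begin{equation}\label{centred}
Z(t)=e^{c_4+c_5/t}\,\E[\mathcal M^{-s}],\qquad\mathcal M:=\int e^{\gamma^2\tilde h}\,\wick{e^{\gamma X^\nu}}\dd\nu,
\end{equation}
with real $c_4,c_5$ and a bounded function $\tilde h$, all independent of $\gamma$. For $x\in H^1$ with $\int x\dd\nu=0$, put
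\[
S(x):=\tfrac12\|x\|^2+\kappa\log\int e^x\dd\nu .
\]
By the inequalities of Jensen, H\"older and Moser--Trudinger,
\begin{equation}\label{MT}
0\le\log\int e^x\dd\nu\lesssim1+\|x\|^2 .
\end{equation}

\begin{lemma}\label{kernel}
Let $\mathcal K=\sum_{j\ge J}\mathcal K_j$, where $|\mathcal K_j|\lesssim1$ and $\sup_{z'}\|\mathcal K_j(\cdot,z')\|_2\lesssim2^{-j}$. Then $\|\mathcal K(\cdot,z')\|_{L^p(\nu)}\lesssim p\,2^{-cJ/p}$ for $p\ge2$, and $\int e^{c|\mathcal K(\cdot,z')|}\dd\nu\le2$, uniformly in $z'$.
\end{lemma}

\begin{proof}
Since $\mathrm d\nu/\mathrm dv\in L^q$, H\"older's inequality and interpolation give $\|\mathcal K_j(\cdot,z')\|_{L^p(\nu)}\lesssim2^{-cj/p}$. We sum over $j$ and then expand the exponential.
\end{proof}

Given $m\ge0$, write $X^\nu=X^<+X^>$, where $X^<$ consists of the first $2m$ modes of $X$ with their $\nu$-averages subtracted. The two parts are independent. The variable $x=\gamma X^<$ has density $(t/2\pi)^me^{-t\|x\|^2/2}$ on a space $E_m$ of dimension $2m$. Let $G^>$ be the covariance of $X^>$. We group the eigenvalues dyadically and apply \eqref{weyl} and Lemma \ref{kernel}. This yields $\theta\in(0,1]$, independent of $m$, such that
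\begin{equation}\label{high}
\sup_{z'}\int e^{2\theta|G^>(\cdot,z')|}\dd\nu\le2,\qquad
\epsilon_m:=\sup_{z'}\|G^>(\cdot,z')\|_{L^3(\nu)}\to0\quad(m\to\infty).
\end{equation}
The first bound also holds for the finite truncations of $X^>$.

\subsection{Bounds on the high modes}

For $F\in L^3(\nu)$ define $\Xi(F):=\int F\,(\wick{e^{\gamma X^>}}-1)\dd\nu$ and
\[
\mu_k(F,\hbar):=\int_{\Sigma^k}\prod_iF(y_i)\sum_{\mathcal G}\prod_{\{i,j\}\in\mathcal G}\big(e^{\hbar G^>(y_i,y_j)}-1\big)\dd\nu^{\otimes k},
\]
where $\mathcal G$ runs over the graphs on $\{1,\dots,k\}$ without isolated vertices, and $\mu_0=1$. By inclusion--exclusion, $\E\,\Xi(F)^k=\mu_k(F,\gamma^2)$ for $\gamma^2\le\theta/k$.

\begin{lemma}\label{pos}
If $\epsilon_m\le1$, $\hbar\in\C$ and $|\hbar|\le\theta/k$, then $|\mu_k(F,\hbar)|\le(3\sqrt{\epsilon_m}\,\|F\|_{L^3(\nu)})^k$.
\end{lemma}

\begin{proof}
Put $w_{ij}=|\hbar G^>(y_i,y_j)|$. By two-colouring a spanning forest of $\mathcal G$, we find a set $I$ with $|I|\ge k/2$ such that each vertex of $I$ has a neighbour outside $I$. Since $e^w-1\le we^w$, the sum over $\mathcal G$ is bounded in modulus by
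\[
\sum_{|I|\ge k/2}\ \prod_{i\in I}\Big(\sum_{j\notin I}w_{ij}\Big)\exp\Big(\sum_{i<j}w_{ij}\Big).
\]
We use H\"older's inequality with three exponents equal to $3$. Integrating first over the $y_i$ with $i\in I$, we see that the product has norm at most $\epsilon_m^{k/2}$. By convexity,
\[
\exp\Big(3\sum_{i<j}w_{ij}\Big)\le\frac1k\sum_i\prod_{j\ne i}e^{2\theta|G^>(y_i,y_j)|},
\]
so the exponential has norm at most $2^{k/3}$ by \eqref{high}. There are at most $2^k$ sets $I$.
\end{proof}

\begin{lemma}\label{neg}
Let $F\ge0$, $\int F\dd\nu=1$, $\gamma^2\le\theta$ and $p>0$. Then $\E(1+\Xi(F))^{-p}\le C2^pe^{Cp^2\gamma^2}$, where $C$ depends on an upper bound for $\|F\|_{L^2(\nu)}$ but not on $m$.
\end{lemma}

\begin{proof}
We use Talagrand's concentration argument, as in \cite{CH}. By Fatou's lemma we may truncate $X^>$ to finitely many modes. Let $\mathcal N=F\,\wick{e^{\gamma X^>}}\,\nu$. By \eqref{high} and Schur's test, $\E\mathcal N(\Sigma)^2$ and $\E\iint G^>\dd\mathcal N\dd\mathcal N$ are bounded. The inequalities of Paley--Zygmund and Markov then show that the event
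\[
\Big\{\mathcal N(\Sigma)\ge\tfrac12,\ \iint G^>\dd\mathcal N\dd\mathcal N\le C\Big\}
\]
has probability at least $c$. Shift a field in this event by a Cameron--Martin vector $x$. Then $|\int x\dd\mathcal N|\le C\|x\|$, so the new total mass is at least $\frac12e^{-C\gamma\|x\|}$ by Jensen's inequality. By Gaussian concentration, the Cameron--Martin distance to the event exceeds $r$ with probability at most $Ce^{-r^2/4}$. The claim follows.
\end{proof}

\subsection{The expansion and its remainder term}

Fix $A\ge1$. Let $h_m=\tilde h-\frac12\Var X^<$, and for $x\in E_m$ set
\[
I(x,\hbar):=\int e^{x+\hbar h_m}\dd\nu,\qquad F:=\frac{e^{x+h_m/t}}{I(x,1/t)},\qquad
\mathfrak a(x,t):=\frac{e^{c_4+c_5/t}}{I(x,0)^{s_0}}\Big(\frac{I(x,1/t)}{I(x,0)}\Big)^{-s}.
\]
Then $\mathcal M=I(x,1/t)(1+\Xi(F))$. The explicit terms of the expansion are
\begin{equation}\label{Zk}
Z_k(t):=\Big(\frac t{2\pi}\Big)^m\int_{S\le A}e^{-tS(x)}\varphi_k(x,t)\dd x,\qquad
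\varphi_k:=\mathfrak a\,\binom{-s}k\,\mu_k(F,1/t).
\end{equation}

\begin{lemma}\label{rem}
Let $k_*=\lfloor\theta t/3\rfloor$. If $m$ is large enough in terms of $A$, then
\[
Z(t)=\sum_{k<k_*}Z_k(t)+O_{A,m}\big(e^{-(cA-C)t}\big)\qquad\text{as }t\to+\infty,
\]
where $c\le1$ and $C$ do not depend on $A$ or $m$.
\end{lemma}

\begin{proof}
Lemma \ref{neg} with $m=0$ gives $\E\mathcal M^{-2s}\le e^{Ct}$. By \eqref{MT}, the event $S(\gamma X^<)>A$ has probability $O_m(e^{-(cA-C)t})$. By the Cauchy--Schwarz inequality, its contribution to \eqref{centred} is admissible.

If $S(x)\le A$ and $t$ is large, then $\|F\|_{L^3(\nu)}\le C_A$ and $|\mathfrak a|\le C_{A,m}$. The Taylor remainder of $(1+\Xi)^{-s}$ at order $k_*$ is at most
\[
2^{s+k_*}|\Xi|^{k_*}\big(1+(1+\Xi)^{-s-k_*}\big).
\]
By Cauchy--Schwarz and Lemmas \ref{pos} and \ref{neg}, its expectation over $X^>$ is at most $e^{C_At}\epsilon_m^{k_*/2}$. This is $O(e^{-At})$ for large $m$. We integrate over $x$, using $S\ge\frac12\|x\|^2$.
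\end{proof}

\subsection{Borel transforms of the explicit terms}

Let $\mathcal U_\varrho$ be the $\varrho$-neighbourhood of $[0,A]$ in $\C$.

\begin{proposition}\label{expl}
There are $\varrho\in(0,1]$ and $C_A$, independent of $m\ge1$, and $k_0=k_0(A,m)\ge m$ with the following property. Put $\eta=C_A\sqrt{\epsilon_m}$ and $R_k=(k+k_0)/\theta$, and assume $\epsilon_m\le1$. For each $k$ there is a holomorphic function $\mathcal B_k$ on $\mathcal U_\varrho$ such that $|\mathcal B_k|\lesssim_{A,m}\eta^kR_k^m$ and
\[
Z_k(t)=t\int_0^Ae^{-tu}\mathcal B_k(u)\dd u+O_{A,m}\big(e^{-At}t^m(\eta t/R_k)^k\big)\qquad\text{for }t\ge2R_k .
\]
\end{proposition}

\begin{proof}
In this proof $\lesssim$ may depend on $A$ and $m$. The constant $C_A$ in $\eta$ will be increased finitely many times, independently of $m$.

\emph{Step 1: integration over level sets.} Let $\omega\in E_m$ be a unit vector. By \eqref{MT}, there is a complex neighbourhood of $\{r\in\R:|r|\le\sqrt{2A}+1\}$, depending only on $A$, on which $\|e^{r\omega}\|_{L^3(\nu)}\le C_A$ and $\re I(r\omega,0)\ge\frac12$. Choose $k_0$ large. Then $t^{-k}\varphi_k(r\omega,t)$ is holomorphic for such $r$ and for $|t|\ge R_k$, including $t=\infty$. By Lemma \ref{pos}, $|\varphi_k|\lesssim\eta^k$ on $|t|=R_k$.

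The function $S(r\omega)$ is holomorphic and bounded by $C_A$ on the same neighbourhood. It has a double zero at $r=0$, and its second derivative is at least $1$ for real $r$. Hence $r\mapsto r\,(S(r\omega)/r^2)^{1/2}$ has derivative at least $c_A$ on the real interval. Its inverse $r_\omega$ is therefore holomorphic on a neighbourhood of $[-\sqrt A,\sqrt A]$ that depends only on $A$. Since $r_{-\omega}(y)=-r_\omega(-y)$, the function
\[
y\mapsto(2\pi)^{-m}\int\mathrm d\omega\int_0^{r_\omega(y)}\varphi_k(r\omega,t)\,r^{2m-1}\dd r
\]
is even. It is thus holomorphic in $u=y^2$. Let $W_k(u,t)$ be its derivative in $u$. For some $\varrho=\varrho(A)\le1$ we have
\[
Z_k(t)=t^m\int_0^Ae^{-tu}W_k(u,t)\dd u,\qquad|W_k|\lesssim\eta^k\quad\text{on }\mathcal U_{2\varrho}\times\{|t|=R_k\}.
\]

\emph{Step 2: Laplace inversion.} Define
\[
H_k(u,u'):=\frac1{2\pi\ii}\oint_{|\tau|=R_k}\frac{W_k(u,\tau)}{\tau^{k+1}}\,e^{\tau u'}\dd\tau,\qquad
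D_k(u):=\int_0^uH_k(u',u-u')\dd u' .
\]
Then $|H_k|\lesssim(\eta/R_k)^ke^{R_k|u'|}$, and $t^{-k-1}W_k(u,t)=\int_0^\infty e^{-tu'}H_k(u,u')\dd u'$ for $t>R_k$. Let $p=k+m\le R_k$. We absorb a factor $e^{(A+2)/\theta}/\varrho$ into $C_A$. Cauchy's estimates then give
\[
|D_k^{(j)}|\lesssim\eta^kR_k^{j-k}\quad\text{on }\mathcal U_\varrho,\qquad0\le j\le p .
\]
Let $t\ge2R_k$. In the double integral for $Z_k$, the region $u+u'>A$ contributes an error of the stated size. The rest equals $t^{p+1}\int_0^Ae^{-tu}D_k\dd u$. We integrate by parts $p$ times. The boundary terms at $A$ are again of the stated size, and what remains is
\begin{equation}\label{poly}
\sum_{j<p}D_k^{(j)}(0)\,t^{p-j}+t\int_0^Ae^{-tu}D_k^{(p)}(u)\dd u .
\end{equation}
We take $\mathcal B_k=D_k^{(p)}$.

\emph{Step 3: the polynomial in \eqref{poly} vanishes.} It suffices to show that $Z_k(t)$ is bounded as $t\to+\infty$, for fixed $k$. Since $\int X^>\dd\nu=0$, the component of $\Xi(F)$ in the first Wiener chaos is $\gamma\int(F-1)X^>\dd\nu$. On $\{S\le A\}$ we have $\|F-1\|_{L^2(\nu)}\lesssim\|x\|+\gamma^2$. By hypercontractivity and \eqref{high}, the sum of the higher components is $O_k(\gamma^2)$ in $L^k$. Hence
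\[
|\varphi_k|\lesssim_kt^k(\gamma\|x\|+\gamma^2)^k=(1+\sqrt t\,\|x\|)^k,
\]
and \eqref{Zk} is bounded because $S\ge\frac12\|x\|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Given $A$, choose $m$ so large that Lemma \ref{rem} applies and $\eta\le e^{-8A/\theta}$. Then $B^A:=\sum_k\mathcal B_k$ is holomorphic on $\mathcal U_\varrho$, and the terms with $k\ge k_*$ add up to $O(e^{-At})$. For large $t$, every $k<k_*$ satisfies $t\ge2R_k$. Also $\sum_k(\eta t/R_k)^k\le e^t$. Therefore
\[
Z(t)=t\int_0^Ae^{-tu}B^A(u)\dd u+O_A\big(e^{-(cA-C)t}\big).
\]
For large $A$, the Taylor coefficients of $B^A$ at $0$ are fixed by the asymptotic expansion of $Z$. Hence the $B^A$ are restrictions of a single real analytic function $B$. To obtain \eqref{eqA}, apply the last formula with $A'\ge A$ such that $cA'-C\ge A$, and discard the integral over $[A,A']$. \qed

\section{Analysis at complex coupling}\label{sec3}

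In this section $t$ is complex, and we write
\[
\rho:=\re t>0,\qquad T:=|t|,\qquad\sigma:=\rho/T .
\]

\subsection{A variational inequality}

For an entire function $F$ on $\C^n$ with $|F(z)|\le Ce^{C|\im z|^2}$, let
\[
\mathcal E_tF(z):=\Big(\frac t{2\pi}\Big)^{n/2}\int_{\R^n}F(z+x)\,e^{-t|x|^2/2}\dd x .
\]
This function is again entire and obeys a bound of the same form. Let $Y$ be a standard Gaussian vector in $\R^n$.

\begin{lemma}\label{BD}
For all $z\in\C^n$ and $p\in\R^n$,
\[
\log|\mathcal E_tF(z)|\le\E\sup_{\alpha\in\R^n}\Big\{\log\big|F(z+t^{-1/2}Y+\alpha+\ii p)\big|-\frac\rho4|\alpha|^2\Big\}+\frac{T^2}\rho|p|^2 .
\]
\end{lemma}

\begin{proof}
Let $u(r,\cdot)=\mathcal E_{t/(1-r)}F$ for $0\le r<1$, and $u(1,\cdot)=F$. Then $\partial_ru+\frac1{2t}\sum_i\partial_{z_i}^2u=0$. For $\epsilon>0$ put
\[
L:=\tfrac12\log(|u|^2+\epsilon^2),\qquad q=q_1+\ii q_2:=\frac{\bar u\,\partial_zu}{|u|^2+\epsilon^2},\qquad b:=\frac{2q_1}\rho .
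\]
With $W$ a Brownian motion in $\R^n$, consider
\[
\mathrm dz_r=t^{-1/2}\dd W_r+\big(b(r,z_r)+\ii p\big)\dd r,\qquad z_0=z .
\]
The process $\im z_r$ does not involve $b$, and $b$ is bounded and Lipschitz wherever $\im z$ is bounded. So there is a solution on $[0,1]$. By It\^o's formula, the drift of $L(r,z_r)$ is
\[
q_1\cdot b-q_2\cdot p+\frac{|\partial_zu|^2}{2T(|u|^2+\epsilon^2)}-|\re(t^{-1/2}q)|^2\ \ge\ q_1\cdot b-q_2\cdot p-\frac12\re\frac{q\cdot q}t ,
\]
where $q\cdot q$ is bilinear. With $q_3=q_2-\rho^{-1}(\im t)q_1$, we have $\re(q\cdot q/t)=|q_1|^2/\rho-\rho|q_3|^2/T^2$. Hence the drift minus $\frac\rho4|b|^2$ is at least
\[
\frac{|q_1|^2}{2\rho}-\frac{\im t}\rho\,q_1\cdot p+\frac{\rho|q_3|^2}{2T^2}-q_3\cdot p\ \ge\ -\frac{T^2}\rho|p|^2 .
\]
Thus $L(r,z_r)-\frac\rho4\int_0^r|b|^2+rT^2|p|^2/\rho$ is a local submartingale. It is bounded above by a multiple of $1+\sup_r|W_r|^2$, so its initial value is at most its expectation at $r=1$. The vector $\alpha=\int_0^1b$ satisfies $|\alpha|^2\le\int_0^1|b|^2$. This proves the claim with $\frac12\log(|F|^2+\epsilon^2)$ in place of $\log|F|$. As $\epsilon\downarrow0$, the suprema decrease to the stated one, by upper semicontinuity and the quadratic penalty. We conclude by monotone convergence.
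\end{proof}

We also need the real inequality of \cite{BoG}. If $\varphi$ is continuous and bounded above, then
\begin{equation}\label{realBD}
\log\E e^{\varphi(Y)}\le\E\sup_{\alpha\in\R^n}\big\{\varphi(Y+\alpha)-\tfrac12|\alpha|^2\big\}.
\end{equation}

\subsection{The regularised model}

Let $X'$ be $X$ plus an independent standard Gaussian constant, and define $M'$ as in \eqref{corr} with $X'$ in place of $X$. For real $t$ and $\beta$, let $U(t,\beta):=\E\exp(-te^\beta M')$. For large $t$ we have
\begin{equation}\label{mellin}
\E[M^{-s}]=e^{-s(s+1)/2t}\,\frac{t^s}{\Gamma(s)}\int_\R e^{s\beta}\,U(t,\beta)\dd\beta .
\end{equation}

Let $c(\lambda)$ be the eigenvalue of the covariance of $X'$ on $e_\lambda$, and let $j(\lambda)$ be the least $j\ge0$ with $\lambda\le4^j$. We split $c(\lambda)=\sum_{j\ge j(\lambda)}\frac344^{j(\lambda)-j}c(\lambda)$. This gives
\[
X'=\sum_{j\ge0}X_j,\qquad X_j=\mathcal C_j^{1/2}Y_j,\qquad\mathcal C_j\asymp4^{-j}P_j,
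\]
with independent standard Gaussian vectors $Y_j\in\Ran P_j$. By \eqref{weyl}, $\E X_j(z)^2\lesssim1$ and $\E|\nabla X_j(z)|^2\lesssim4^j$.

For large $N$, let $(x_i)$ be a maximal $2^{-N}$-separated subset of $\Sigma$. Let $\Sigma_i$ be its Voronoi cells and $w_i=\int_{\Sigma_i}f\dd v$. We write $[u]_i$ for the average of $u$ over the ball $B(x_i,2^{-N-2})$, and $i\sim i'$ if $0<d(x_i,x_{i'})\le2^{3-N}$. Choose a partition of unity $(\psi_i)$ such that $\psi_i=1$ on this ball, $\psi_i=0$ outside $B(x_i,2^{1-N})$, and $|\nabla\psi_i|\lesssim2^N$. For a vector $\Theta=(\Theta^i)$ put $\widehat\Theta=\sum_i\Theta^i\psi_i$. Then $[\widehat\Theta]_i=\Theta^i$, and
\begin{equation}\label{interp}
\|\widehat\Theta\|_2^2\lesssim4^{-N}\sum_i|\Theta^i|^2,\qquad
\|\nabla\widehat\Theta\|_2^2\lesssim\sum_{i\sim i'}|\Theta^i-\Theta^{i'}|^2,\qquad
\sum_i[u]_i^2\lesssim4^N\|u\|_2^2 .
\end{equation}

Put $L=N+2$. For $0\le j\le L$ define
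\[
m_j^i:=4^{-j}\max\Big\{1,\ \max_k\big(d(x_i,z_k)+2^{-j}\big)^{-\chi_k}\Big\},\qquad
\Lambda_j^i:=\frac{w_i}{m_j^i},
\]
and let $r_j^i:=m_j^i/m_{j+1}^i$ for $j<L$. By \eqref{fbound}, $w_i\asymp m_N^i$. Since all $\chi_k<2$, there is $r_0>1$ such that
\begin{equation}\label{mprop}
r_0\le r_j^i\le4,\qquad\Lambda_j^i\gtrsim4^{j-N},\qquad\Lambda_L^i\asymp1,\qquad\sum_i\Lambda_1^i\lesssim1,\qquad
\Big|\log\frac{m_j^i}{m_j^{i'}}\Big|\lesssim2^{j-N}\ \ (i\sim i').
\end{equation}

Fix $T_0$, and restrict $t$ to $\mathcal D:=\Omega_K\cap\{T_0/2<|t|<2T_0\}$. Let $\zeta_i$ be further independent centred Gaussians of variance $1/T_0$, and set
\[
\xi_j^i:=\frac{[X_j]_i}{\sqrt t}-\frac{\Var[X_j]_i}{2t}+\mathbf 1_{j=0}\,\frac{h(x_i)}t\quad(0\le j\le N),\qquad
\xi_{N+1}^i:=\zeta_i-\frac1{2T_0}.
\]
Note that $\E e^{\xi_j^i}=1$ for $j\ge1$. For real $t$ define
\[
U_N(t,\beta):=\E\exp\Big(-te^\beta\sum_iw_i\exp\sum_{j<L}\xi_j^i\Big).
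\]
The following facts are proved in Appendix \ref{app}.

\begin{lemma}\label{aux}
\begin{itemize}
\item[(i)] For $K$ large and real $t\in\mathcal D$, we have $U_N(t,\beta)\to U(t,\beta)$ as $N\to\infty$.
\item[(ii)] If $j\le N$ and $u\in\Ran P_j$, then $\sum_i\Lambda_j^i[u]_i^2\lesssim4^j\|u\|_2^2$.
\item[(iii)] If $\alpha_j\in\Ran P_j$ for $j\le N$ and $V_j=\sum_{l<j}\alpha_l$, then $\int\max_j|\nabla V_j|^2\dd v\lesssim\sum_j4^j\|\alpha_j\|_2^2$.
\end{itemize}
\end{lemma}

Integrating out the $\zeta_i$ produces the function
\begin{equation}\label{F}
F(\phi):=\prod_i\Big(\frac{T_0}{2\pi}\Big)^{1/2}\int_\R\exp\Big(-\frac{T_0}2\Big(y-\phi^i+\frac1{2T_0}\Big)^2-te^\beta w_ie^y\Big)\dd y ,
\end{equation}
evaluated at $\phi^i=\sum_{j\le N}\xi_j^i$. For $\re t>0$ it is entire in $\phi$, and $|F(\phi)|\le e^{T_0|\im\phi|^2/2}$. This bound is the reason for introducing the $\zeta_i$. We extend $U_N$ holomorphically to $\re t>0$ by replacing the expectation over each $t^{-1/2}Y_j$ with $\mathcal E_t$. The main estimate of this section is the following.

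\begin{proposition}\label{main}
If $K$ is large, then $\log|U_N(t,\beta)|\le\rho\,(C-c\beta_+^2)$ for all $t\in\mathcal D$, $\beta\in\R$ and $N\ge\max(\beta,C)$. The constants do not depend on $T_0$.
\end{proposition}

\subsection{The choice of the imaginary shift}

Let $\epsilon,\delta\in(0,1)$ be small constants, to be fixed later. Put $\vartheta=\delta\sigma$ and
\[
\mathcal F:=\{a+\ii b:\ |b|\le\vartheta a_-\}.
\]
This is a narrow sector around the negative axis, together with the positive axis. Let $\Pi:\C\to\mathcal F$ be the vertical projection, which keeps $a$ and replaces $b$ by the nearest point of $[-\vartheta a_-,\vartheta a_-]$. Given real numbers $\alpha_j^i$, define $y_j^i=a_j^i+\ii b_j^i$ by
\begin{equation}\label{rec}
y_0^i:=\beta+\log(m_0^i/\epsilon),\qquad y_{j+1}^i:=\Pi\big(y_j^i-\log r_j^i+\xi_j^i+\alpha_j^i\big).
\end{equation}
Then
\begin{equation}\label{yform}
y_j^i=\beta+\log(m_j^i/\epsilon)+\sum_{l<j}(\xi_l^i+\alpha_l^i)+\ii\,\Theta_j^i ,
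\end{equation}
where $\Theta_j^i\in\R$ is the total displacement caused by the first $j$ projections. One should think of $\epsilon e^{y_j^i}$ as the mass of a ball of radius $2^{-j}$ around $x_i$.

We may assume that $U_N(t,\beta)\ne0$. We apply Lemma \ref{BD} to $Y_0,\dots,Y_N$ in turn. At step $j$ we shift the field by $\ii p_j$, where $p_0=0$ and
\[
p_j:=P_j\widehat\Theta_j-P_{j-1}\widehat\Theta_{j-1}\in\Ran P_j .
\]
This depends only on the earlier steps. We let $\alpha_j\in\Ran P_j$ be the real shift of the field given by a measurable maximiser, and put $\alpha_j^i=[\alpha_j]_i$. In the variable $Y_j$, a shift $u$ of the field has squared length comparable to $4^j\|u\|_2^2$. After step $N$, the argument of $F$ is
\[
\phi^i=\sum_{j\le N}(\xi_j^i+\alpha_j^i)+\ii[P_N\widehat\Theta_N]_i .
\]

In \eqref{F} we now move the contour to $y=y_L^i-\beta-\log(m_L^i/\epsilon)$. Here $y_L^i$ is given by \eqref{rec} with $\alpha_{N+1}^i=0$, and is regarded as a function of $\zeta_i\in\R$. The new contour is real for large $\zeta_i$ and has bounded imaginary part, so Cauchy's theorem applies. On it,
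\[
y-\phi^i+\frac1{2T_0}=\zeta_i+\ii[\widehat\Theta_L-P_N\widehat\Theta_N]_i,\qquad e^\beta w_ie^y=\epsilon\Lambda_L^ie^{y_L^i}.
\]
For $y=a+\ii b\in\mathcal F$ define
\[
D(y):=a_--|b|/\vartheta\ge0,\qquad\Psi(y):=e^{-2D(y)},\qquad q(y):=e^{-3a_-/2}.
\]
Whenever $\Pi$ moves a point, $D$ vanishes at its image. Hence $|\mathrm dy/\mathrm d\zeta_i|\le e^{\Psi(y_L^i)}$. We take absolute values and apply \eqref{realBD} to $(\zeta_i)$. A measurable maximiser defines $(\alpha_{N+1}^i)$.

In all these steps, the imaginary parts are bounded by a multiple of $\sum_{i,j}|\xi_j^i|$. So the logarithms have integrable upper bounds, the shifts $\alpha_j$ are square integrable, and the inequalities may be chained. We introduce
\begin{align*}
\mathcal A&:=\E\Big[\sum_{j\le N}4^j\|\alpha_j\|_2^2+\sum_i(\alpha_{N+1}^i)^2\Big],&
\mathcal S&:=\E\sum_{j\le N}4^j\|\widehat\Theta_L-P_j\widehat\Theta_j\|_2^2,\\
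\mathcal Q&:=\E\sum_{j=1}^{L-1}\sum_i\Lambda_j^i\,q(y_j^i),&
\mathcal P&:=\E\sum_{j=1}^L\sum_i\Lambda_j^i\,\Psi(y_j^i).
\end{align*}
Each $p_j$ is the difference of two of the functions occurring in $\mathcal S$. With $\omega:=t/\rho$, we have therefore shown that
\begin{equation}\label{master}
\frac1\rho\log|U_N|\le-\epsilon\,\E\sum_i\Lambda_L^i\re\big(\omega e^{y_L^i}\big)-c\mathcal A+\frac C{\sigma^2}\mathcal S+\frac C\rho\mathcal P .
\end{equation}
In \eqref{master} and in the next two subsections, constants do not depend on $\epsilon$, $\delta$ or $K$.

We measure the noise by
\[
n_j^i:=\frac2\vartheta\Big(|\xi_j^i|+2^{N-j}\sum_{i'\sim i}|\xi_j^i-\xi_j^{i'}|\Big).
\]
This variable is independent of the steps before $j$. Since $\vartheta\sqrt T\ge\delta K$ on $\Omega_K$, the bounds on $X_j$ and $\nabla X_j$ give
\begin{equation}\label{noise}
\E\exp\big((n_j^i/\eta)^2\big)\le2,\qquad\eta:=C/(\delta K).
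\end{equation}
This is where the shape of $\Omega_K$ matters.

\subsection{Bounds on the potential term}

Note that $\re\omega=1$ and $|\omega|\vartheta=\delta$. For $y=a+\ii b\in\C$ define
\[
H(a):=\frac{e^a}{(1+e^{a/2})^2},\qquad\Phi(y):=H(a)+\re\big(\omega(e^y-e^a)\big)\le\re(\omega e^y).
\]
On $\mathcal F$, the second term of $\Phi$ is bounded in modulus by $a_-e^{-a_-}$. Hence $\Phi\circ\Pi$ is bounded. It is also Lipschitz, with
\begin{equation}\label{lip}
|\partial_a(\Phi\circ\Pi)|\lesssim e^{-3a_-/4},\qquad|\partial_b(\Phi\circ\Pi)|\le|\omega| .
\end{equation}

\begin{lemma}\label{step}
Let $y\in\mathcal F$ and $r\in[r_0,4]$. Let $\xi\in\C$, $n\ge2|\xi|/\vartheta$ and $\alpha\in\R$ be random variables with $\E e^\xi=1$ and $\E e^{(n/\eta)^2}\le2$, where $\eta$ is small. No independence is assumed. Then $y':=\Pi(y-\log r+\xi+\alpha)$ satisfies
\begin{align}
r\,\E\Phi(y')&\ge\Phi(y)+c\,q(y)-C\eta\,\Psi(y)-C\,\E\alpha^2,\label{step1}\\
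r\,\E\Psi(y')&\le(1-c)\Psi(y)+4q(y)+C\,\E\alpha^2 .\label{step2}
\end{align}
\end{lemma}

\begin{proof}
Write $y=a+\ii b$, $y^0=y-\log r\in\mathcal F$ and $y^1=y^0+\xi$. First,
\[
r\Phi(y^0)-\Phi(y)=e^a\big[(1+r^{-1/2}e^{a/2})^{-2}-(1+e^{a/2})^{-2}\big]\gtrsim q(y).
\]
Next, we claim that
\[
|\E\Phi(\Pi y^1)-\Phi(y^0)|\lesssim\eta\big(q(y)+\Psi(y)\big).
\]
For $a\ge0$ this follows from \eqref{lip}, since $q(y)=1$. Let $a<0$. Then $|y^1-\Pi y^1|\le\vartheta(n-D(y))_+$, so
\[
\E|\Phi(\Pi y^1)-\Phi(y^1)|\le\E\big[e^n(n-D(y))_+\big]\lesssim\eta\,\Psi(y).
\]
Moreover, $\Phi(y)=\re(\omega e^y)-k(a)$ with $k(a)=e^a-H(a)$. We have $\E e^{y^1}=e^{y^0}$ and $|k'(a)|\lesssim e^{3a/2}$. Hence $|\E\Phi(y^1)-\Phi(y^0)|\lesssim\eta\,q(y)$, which proves the claim.

Finally, we use \eqref{lip} if $|\alpha|\le1$ and boundedness otherwise. This gives
\[
|\Phi(y')-\Phi(\Pi y^1)|\lesssim|\alpha|\,e^nq(y)^{1/2}+\alpha^2 .
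\]
These three estimates and Young's inequality imply \eqref{step1}.

If $a\ge0$, then \eqref{step2} is immediate from $\Psi\le1$. If $a<0$, then $D(y')\ge D(y)+\log r-n-|\alpha|$. On the event $|\alpha|\le\frac14\log r_0$, this gives $r\Psi(y')\le r_0^{-1/2}e^{2n}\Psi(y)$. On its complement, $r\Psi(y')\le4\lesssim\alpha^2$.
\end{proof}

We apply Lemma \ref{step} conditionally at the steps $1\le j<L$, multiply by $\Lambda_j^i$, and sum. Since $r_j^i\Lambda_j^i=\Lambda_{j+1}^i$, it follows from \eqref{mprop} and Lemma \ref{aux}(ii) that
\begin{equation}\label{lyap}
\E\sum_i\Lambda_L^i\re\big(\omega e^{y_L^i}\big)\ge c\mathcal Q-C(1+\eta\mathcal P+\mathcal A),\qquad
\mathcal P\lesssim1+\mathcal Q+\mathcal A .
\end{equation}

\subsection{Bounds on the cost of the shift}

\begin{lemma}\label{cost}
If $\eta$ is small, then $\mathcal S\lesssim\vartheta^2(1+\mathcal A+\mathcal P)$.
\end{lemma}

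\begin{proof}
We use the discrete Hardy inequality
\begin{equation}\label{hardy}
\sum_j4^j\Big(\sum_{l\ge j}u_l\Big)^2\lesssim\sum_l4^lu_l^2 .
\end{equation}
Together with $\sum_j4^j\|(1-P_j)u\|_2^2\lesssim\|\nabla u\|_2^2$ and \eqref{interp}, it gives
\begin{equation}\label{Ssplit}
\mathcal S\lesssim\E\sum_i\sum_{j<L}4^{j-N}|\Theta_{j+1}^i-\Theta_j^i|^2+\E\sum_{i\sim i'}|\Theta_L^i-\Theta_L^{i'}|^2 .
\end{equation}
Directly from \eqref{rec}, with $D_j^i:=D(y_j^i)$, we have
\begin{equation}\label{det}
|\Theta_{j+1}^i-\Theta_j^i|\le\vartheta(n_j^i+|\alpha_j^i|),\qquad D_{j+1}^i\ge D_j^i-n_j^i-|\alpha_j^i| .
\end{equation}
Let $J_i$ be the largest $j\le L$ with $\Theta_j^i\ne\Theta_{j-1}^i$, and $J_i=0$ if there is none. Put
\[
\mathcal R_i:=4^{J_i}+\sum_{j<J_i}4^j\big((n_j^i)^4+(\alpha_j^i)^2\big).
\]

\emph{Step 1.} We show that
\begin{equation}\label{Ri}
4^{-N}\sum_i\E\mathcal R_i\lesssim1+\mathcal A+\mathcal P .
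\end{equation}
We drop the index $i$. If $J>0$ then $D_J=0$. Hence $4^J\le1+\sum_j4^j\Psi(y_j)$. By \eqref{det} and \eqref{hardy}, we also have
\[
\sum_{j<J}4^jD_j^2\le C\sum_{j<J}4^j(n_j^2+\alpha_j^2)\le\frac12\sum_{j<J}4^jn_j^4+C4^J+C\sum_j4^j\alpha_j^2 .
\]
Since $n_j^4\le D_j^2+(n_j^4-D_j^2)_+$, it follows that
\[
\mathcal R\lesssim4^J+\sum_{j<L}4^j\alpha_j^2+\sum_{j<L}4^j(n_j^4-D_j^2)_+ .
\]
By \eqref{noise}, the conditional expectation of $(n_j^4-D_j^2)_+$ given the earlier steps is at most $e^{-2D_j}\E[n_j^4e^{2n_j^2}]\lesssim\Psi(y_j)$. We sum over $i$, using $4^{j-N}\lesssim\Lambda_j^i$ and \eqref{interp}, and obtain \eqref{Ri}. By \eqref{det}, this bounds the first term of \eqref{Ssplit}.

\emph{Step 2.} Let $i\sim i'$ with $J:=J_i\ge J_{i'}$. Write $\partial$ for the difference between the values at $i$ and at $i'$, and $V_j^i=\sum_{l<j}\alpha_l^i$. The number $\im\Pi(a+\ii b)$ is the median of $-\vartheta a_-$, $b$ and $\vartheta a_-$. Therefore
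\[
|\partial b_{j+1}|\le\max\big\{|\partial b_j|+|\partial\xi_j|,\ \vartheta|\partial a_{j+1}|\big\}.
\]
Since $b_0=0$, we get $|\partial b_J|\le\vartheta\max_{j\le J}|\partial a_j|+\sum_{j<J}|\partial\xi_j|$. We also have $\partial\Theta_L=\partial\Theta_J$ and $|\partial\xi_j|\le\vartheta2^{j-N}n_j^i$. By \eqref{yform} and \eqref{mprop},
\[
|\partial\Theta_L|\lesssim\vartheta\max_{j\le L}|\partial V_j|+\vartheta2^{-N}\Big(2^J+\sum_{j<J}2^jn_j^i\Big).
\]
By H\"older's inequality, $(\sum_{j<J}2^jn_j^i)^2\lesssim2^J(\sum_{j<J}4^j(n_j^i)^4)^{1/2}\lesssim\mathcal R_i$. So the second term is controlled by \eqref{Ri}. For $j\le N+1$, Poincar\'e's inequality gives
\[
|\partial V_j|^2\lesssim\int_{B(x_i,2^{4-N})}\Big|\nabla\sum_{l<j}\alpha_l\Big|^2\dd v .
\]
The last increment $\alpha_{N+1}$ is controlled directly by $\mathcal A$. Hence Lemma \ref{aux}(iii) yields $\E\sum_{i\sim i'}\max_j|\partial V_j|^2\lesssim\mathcal A$. This bounds the second term of \eqref{Ssplit}.
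\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\begin{proof}[Proof of Proposition \ref{main}]
Recall that $\vartheta=\delta\sigma$, and note that $\rho>K^2$ on $\Omega_K$. Inserting \eqref{lyap} and Lemma \ref{cost} into \eqref{master}, we find
\[
\frac1\rho\log|U_N|\le C-c\epsilon\mathcal Q-(c-C\epsilon)\mathcal A+C\big(\eta+\delta^2+K^{-2}\big)(1+\mathcal Q+\mathcal A).
\]
We first choose $\epsilon$ small, then $\delta$ small, and then $K$ large. The right-hand side is then at most $C-c(\mathcal Q+\mathcal A)$.

It remains to show that $\mathcal Q+\mathcal A\gtrsim\beta^2$ for large $\beta$. Let $j=\lfloor\beta/4\rfloor\le N$. Since $m_j^i\ge4^{-j}$, we have
\[
a_j^i\ge\beta/2+V_j^i-\sum_{l<j}|\xi_l^i| .
\]
The last sum has expectation $O(\beta/K)$, so it is at most $\beta/4$ with probability at least $\frac12$. On that event, either $q(y_j^i)=1$ or $|V_j^i|\ge\beta/4$. In both cases
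\[
4^jq(y_j^i)+\sum_{l<j}4^l(\alpha_l^i)^2\gtrsim\beta^2 .
\]
We take expectations, multiply by $4^{-N}$ and sum over $i$.
\end{proof}

Let $K_0$ be a sufficiently large value of $K$. The set $\mathcal D$, when nonempty, is connected and meets the real axis. By Proposition \ref{main}, Lemma \ref{aux}(i) and Vitali's theorem, $U(\cdot,\beta)$ extends holomorphically to $\mathcal D$. The extensions for different $T_0$ agree on the real axis, and hence on their overlaps. So $U(\cdot,\beta)$ extends to $\Omega_{K_0}$, with $|U|\le e^{\rho(C-c\beta_+^2)}$.

On $\Omega_{K_0}$ we have $\re s\asymp\rho$. The integral in \eqref{mellin} therefore converges locally uniformly, and it is bounded by $e^{C\rho}$. By Stirling's formula and $T\le\rho^2$, the other factors in \eqref{mellin} and \eqref{Zdef} satisfy the same bound. \qed

\section{Proof of Theorem \ref{thmC}}\label{sec4}

We use the following classical fact \cite[Section VI.5]{Yos}. If $\varphi$ is continuous and of at most exponential growth on $[0,\infty)$, then
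\begin{equation}\label{lerch}
\int_0^\infty e^{-wu}\varphi(u)\dd u=O(e^{-Aw})\ \text{ as }w\to+\infty\qquad\Longrightarrow\qquad\varphi=0\text{ on }[0,A].
\end{equation}

\subsection{Existence of the Laplace representation}

Let $Z^A(t):=a_0+\int_0^Ae^{-tu}B'(u)\dd u$. By Theorem \ref{thmA}, $Z-Z^A=O_A(e^{-At})$ on the positive axis. Put $K_1=3(C_0+1)K_0$, and consider
\[
(Z-Z^1)(t)\,e^{t-K_1\sqrt t}
\]
on the upper half of $\Omega_{2K_0}$. This function is bounded on the real part of the boundary. By Theorem \ref{thmB}, it is bounded on the curved part, and it is $O(e^{C|t|})$ in the interior. The domain lies in a quadrant, so the function is bounded by the Phragm\'en--Lindel\"of principle. The same argument applies to the lower half.

Fix $K\ge K_1+1$. Then $Z-Z^1=O(e^{-|t|^{1/2}})$ on $\Omega_K$. An integration by parts in $Z^1$ gives
\[
Z(t)=a_0+O(1/|t|)\qquad\text{on }\Omega_K .
\]
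Let $w=g^{-2}$, so that $t=(\sqrt w+K)^2$. If $\re w>0$, then $|t|\ge|w|$ and
\[
\re t>K^2+\sqrt2\,K|w|^{1/2}\ge K|t|^{1/2}.
\]
Hence $(Z(t)-a_0)/w$ is holomorphic and $O(|w|^{-2})$ on $\re w>0$. By Laplace inversion,
\begin{equation}\label{lap}
Z(t)=w\int_0^\infty e^{-wu}\widetilde B(u)\dd u ,
\end{equation}
where $\widetilde B$ is continuous and $O_\epsilon(e^{\epsilon u})$ for every $\epsilon>0$. It remains to identify $\widetilde B$ with $B_K$.

\subsection{Identification of the Borel transform}

Recall that $w\int_0^\infty e^{-wx}\erfc(yK/\sqrt x)\dd x=e^{-2yK\sqrt w}$. It follows that $Z^A(t)/w$ is the Laplace transform of the bounded continuous function
\[
u\mapsto a_0+\int_0^{\min(u,A)}B'(y)\,e^{-yK^2}\erfc\Big(\frac{yK}{\sqrt{u-y}}\Big)\dd y .
\]
By \eqref{lerch}, this function equals $\widetilde B$ on $[0,A]$. Since $A$ is arbitrary,
\begin{equation}\label{Btilde}
\widetilde B(u)=a_0+u\int_0^1B'(uy)\,e^{-uyK^2}\erfc\Big(\frac{\sqrt u\,yK}{\sqrt{1-y}}\Big)\dd y .
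\end{equation}
The function $\erfc$ is bounded on $\{|\arg z|\le\pi/4\}$. Hence \eqref{Btilde} is analytic on $(0,\infty)$.

We now consider small $u$. By Theorem \ref{thmA}, for small $\gamma$ and all $N$,
\[
|a_N|\le C^{N+1}N!,\qquad\Big|Z-\sum_{n<N}a_n\gamma^{2n}\Big|\le C^{N+1}N!\,\gamma^{2N}.
\]
By \eqref{bn}, $|b_n|\le C^{n+1}\Gamma(1+n/2)$, where constants may now depend on $K$. So the series for $B_K$ converges on some interval $[0,2u_0]$. As a function of complex $g$, the sum $\sum_{n<N}a_n\gamma^{2n}$ is bounded on $|g|\le cN^{-1/2}$, uniformly in $N$. Its Taylor coefficients of order $n<2N$ are the $b_n$. Take $N=\lfloor c'w\rfloor$ with $c'$ small. Then Cauchy's estimates give
\[
Z(t)=\sum_{n<2N}b_ng^n+O(e^{-cw}).
\]
Termwise integration gives the same formula for $w\int_0^{u_0}e^{-wu}B_K(u)\dd u$. We apply \eqref{lerch} to the difference between $\widetilde B$ and a bounded continuous extension of $B_K|_{[0,u_0]}$. It shows that $\widetilde B=B_K$ near $0$. Thus $\widetilde B$ is the analytic continuation of $B_K$, and \eqref{lap} is \eqref{eqC}. \qed

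\begin{remark}\label{regular}
Truncate \eqref{lap} at $u=A$, insert \eqref{Btilde} and use Fubini's theorem. For $0<\gamma<1/K$ this gives
\[
Z(\gamma^{-2})=a_0+\lim_{A\to\infty}\int_0^Ae^{-u/\gamma^2}B'(u)\,\phi_A(u)\dd u,
\]
where
\[
\phi_A(u):=w\,e^{2uK\sqrt w}\int_0^{A-u}e^{-wx}\erfc\Big(\frac{uK}{\sqrt x}\Big)\dd x .
\]
The weights $\phi_A$ lie in $[0,1]$ and increase to $1$ as $A\to\infty$. In particular, whenever the ordinary Borel integral $a_0+\int_0^\infty e^{-u/\gamma^2}B'(u)\dd u$ converges absolutely, it equals $Z$.
\end{remark}

\appendix

\section{Proofs of auxiliary results for the regularisation}\label{app}

\begin{proof}[Proof of Lemma \ref{aux}]
(i) Let $A_Nu$ be the function equal to $[u]_i$ on $\Sigma_i$. The operators $A_N$ are uniformly bounded on $L^2$ and on $L^\infty$, and they converge strongly to the identity on $L^2$. Put $X^N=\sum_{j\le N}A_NX_j$. Its covariance is $\sum_{j\le N}A_N\mathcal C_jA_N^*$, and its covariance with $X'$ is $\sum_{j\le N}A_N\mathcal C_j$. By \eqref{weyl}, both kernels satisfy the assumptions of Lemma \ref{kernel} uniformly in $N$. By dominated convergence in $j$, both converge in $L^2(\Sigma^2)$ to the covariance of $X'$.

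For small $\gamma$, the exponentials of $\gamma^2$ times these kernels are therefore uniformly integrable with respect to $\nu\otimes\nu$. Expanding the square shows that $\sum_iw_i\exp\sum_{j\le N}\xi_j^i\to M'$ in $L^2$. The factors $e^{\xi_{N+1}^i}$ are independent and have mean one. Including them changes the sum by a variable whose second moment is at most a constant times
\[
\sum_i\iint_{\Sigma_i\times\Sigma_i}e^{\gamma^2\E X^N(z)X^N(z')}\dd\nu\dd\nu .
\]
This tends to zero by uniform integrability. Bounded convergence now gives (i).

(ii) If $d(x_i,z_k)\ge2^{-j}$ for all $k$, then $\Lambda_j^i\lesssim4^{j-N}$, and we use \eqref{interp}. The points with $d(x_i,z_k)<2^{-j}$ have total weight $\sum w_i\lesssim2^{-j(2-\chi_k)}$, and each has $m_j^i\gtrsim2^{-j(2-\chi_k)}$. They contribute at most $C\|u\|_\infty^2$, which is $O(4^j\|u\|_2^2)$ by \eqref{weyl}.

(iii) Let $V=V_{N+1}$. Fix an eigenfunction $e_\lambda$, denote the corresponding coefficients by a tilde, and put $\mathfrak b^2=\sum_l4^l\tilde\alpha_l^2$. Since $\tilde\alpha_l=0$ for $l<j(\lambda)$, we have
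\[
\sum_{l\ge j}|\tilde\alpha_l|\lesssim2^{-\max(j,j(\lambda))}\,\mathfrak b .
\]
In particular $\lambda\tilde V^2\lesssim\mathfrak b^2$. The coefficient of $V_j-e^{4^{-j}\Delta}V$ is bounded by $e^{-\lambda4^{-j}}|\tilde V|$ if $j\le j(\lambda)$, and by $\lambda4^{-j}|\tilde V|+C2^{-j}\mathfrak b$ otherwise. Summing over $j$ and over the eigenfunctions, we get
\[
\|\nabla V\|_2^2+\sum_j\big\|\nabla(V_j-e^{4^{-j}\Delta}V)\big\|_2^2\lesssim\sum_j4^j\|\alpha_j\|_2^2 .
\]
Finally, $|\nabla e^{r\Delta}V|\le e^{Cr}e^{r\Delta}|\nabla V|$ by the Bakry--\'Emery gradient bound \cite{BGL}. The maximal operator $\sup_re^{r\Delta}$ is bounded on $L^2$ by Stein's theorem \cite{Ste}. This proves (iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGL} D.~Bakry, I.~Gentil, M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.
\bibitem{BaG} N.~Barashkov, M.~Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. \textbf{169} (2020), 3339--3415.
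\bibitem{BCMM} N.~Benjamin, S.~Collier, A.~Maloney, V.~Meruliya, \emph{Resurgence in Liouville theory}, arXiv:2408.14574.
\bibitem{BoG} S.~G.~Bobkov, F.~G\"otze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. \textbf{163} (1999), 1--28.
\bibitem{BD} M.~Bou\'e, P.~Dupuis, \emph{A variational representation for certain functionals of Brownian motion}, Ann. Probab. \textbf{26} (1998), 1641--1659.
\bibitem{CH} P.~Carmona, Y.~Hu, \emph{On the partition function of a directed polymer in a Gaussian random environment}, Probab. Theory Related Fields \textbf{124} (2002), 431--457.
\bibitem{Cer} B.~Cercl\'e, \emph{Around the semi-classical limit of boundary Liouville conformal field theory}, arXiv:2512.01430.
\bibitem{DKRV} F.~David, A.~Kupiainen, R.~Rhodes, V.~Vargas, \emph{Liouville quantum gravity on the Riemann sphere}, Comm. Math. Phys. \textbf{342} (2016), 869--907.
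\bibitem{DRV} F.~David, R.~Rhodes, V.~Vargas, \emph{Liouville quantum gravity on complex tori}, J. Math. Phys. \textbf{57} (2016), 022302.
\bibitem{Eca} J.~\'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, 1992.
\bibitem{EMS} J.-P.~Eckmann, J.~Magnen, R.~S\'en\'eor, \emph{Decay properties and Borel summability for the Schwinger functions in $P(\Phi)_2$ theories}, Comm. Math. Phys. \textbf{39} (1975), 251--271.
\bibitem{GRV} C.~Guillarmou, R.~Rhodes, V.~Vargas, \emph{Polyakov's formulation of $2d$ bosonic string theory}, Publ. Math. IH\'ES \textbf{130} (2019), 111--185.
\bibitem{HMW} D.~Harlow, J.~Maltz, E.~Witten, \emph{Analytic continuation of Liouville theory}, J. High Energy Phys. (2011), no.~12, 071.
\bibitem{KRV} A.~Kupiainen, R.~Rhodes, V.~Vargas, \emph{Integrability of Liouville theory: proof of the DOZZ formula}, Ann. of Math. \textbf{191} (2020), 81--166.
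\bibitem{LRVc} H.~Lacoin, R.~Rhodes, V.~Vargas, \emph{Complex Gaussian multiplicative chaos}, Comm. Math. Phys. \textbf{337} (2015), 569--632.
\bibitem{LRV} H.~Lacoin, R.~Rhodes, V.~Vargas, \emph{The semiclassical limit of Liouville conformal field theory}, arXiv:1903.08883.
\bibitem{MS} J.~Magnen, R.~S\'en\'eor, \emph{Phase space cell expansion and Borel summability for the Euclidean $\varphi^4_3$ theory}, Comm. Math. Phys. \textbf{56} (1977), 237--276.
\bibitem{Mau} B.~Maurey, \emph{Some deviation inequalities}, Geom. Funct. Anal. \textbf{1} (1991), 188--197.
\bibitem{MV} P.~Menotti, G.~Vajente, \emph{Semiclassical and quantum Liouville theory on the sphere}, arXiv:hep-th/0411003.
\bibitem{Pol} A.~M.~Polyakov, \emph{Quantum geometry of bosonic strings}, Phys. Lett. B \textbf{103} (1981), 207--210.
\bibitem{Sok} A.~D.~Sokal, \emph{An improvement of Watson's theorem on Borel summability}, J. Math. Phys. \textbf{21} (1980), 261--263.
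\bibitem{Ste} E.~M.~Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.
\bibitem{TT} L.~A.~Takhtajan, L.-P.~Teo, \emph{Quantum Liouville theory in the background field formalism I. Compact Riemann surfaces}, Comm. Math. Phys. \textbf{268} (2006), 135--197.
\bibitem{Yos} K.~Yosida, \emph{Functional Analysis}, sixth edition, Springer, 1980.
\end{thebibliography}

\end{document}
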